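\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}

\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\Sz}{\operatorname{Sz}}
\newcommand{\Cz}{\operatorname{Cz}}

\begin{document}

\title{Ultrapowers, Szlenk indices and uniform homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that uniformly homeomorphic super-reflexive Banach spaces have
linearly isomorphic ultrapowers, with no loss in the constant. This settles
for super-reflexive spaces a question which goes back to Heinrich and
Mankiewicz. We also show that the convex Szlenk index of the dual is
quantitatively a uniform invariant of these spaces.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

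Uniformly homeomorphic Banach spaces have the same finite-dimensional
subspaces, up to a fixed constant. This theorem of Ribe \cite{R1} was
explained by Heinrich and Mankiewicz \cite{HM}, who showed that such spaces
have Lipschitz isomorphic ultrapowers. For super-reflexive spaces they
deduced that each space is isomorphic to a complemented subspace of an
ultrapower of the other. This gives linearly isomorphic ultrapowers when
Pe{\l}czy\'nski's decomposition method applies. To our knowledge it has
remained open, even for super-reflexive spaces, whether uniformly
homeomorphic spaces always have linearly isomorphic ultrapowers. Later work
on the local theory, notably \cite{JMS}, concerns complemented subspaces.

An affirmative answer is the final form of Ribe's theorem: it says that
\emph{every} isomorphic property which holds for a space exactly when it
holds for its ultrapowers is a uniform invariant (see \cite{HH} for the
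logical meaning of this). The passage to ultrapowers cannot be avoided.
Uniformly homeomorphic spaces need not be isomorphic, even if they are
separable and super-reflexive (\cite{R2}, \cite{AL}), and it is now known
that Lipschitz isomorphic separable spaces need not be isomorphic either
(\cite{O}, see also \cite{T}). In this paper we give the affirmative answer
for all super-reflexive spaces.

Ultrapowers do not record asymptotic structure. On that side, Godefroy,
Kalton and Lancien \cite{GKL} proved that the convex Szlenk index, which
measures asymptotic uniform smoothness, is a uniform invariant. Our second
aim is to supply the counterpart of their theorem for asymptotic uniform
convexity.

Let us describe the contents. Section 2 collects what we need about
ultrapowers. Section 3 contains the main tool. The derivative of a Lipschitz
isomorphism $f$ has no reason to be onto, and the derivatives of $f$ and
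$f^{-1}$ may exist at unrelated points. We therefore work with a property of
the whole map: $f$ \emph{splits} along $e$ if $f(x+te)=f(x)+tf(e)$ for all
$x$ and $t$. This property is symmetric in $f$ and $f^{-1}$, and it survives
rescalings and ultraproducts. We show that any prescribed directions can be
made to split, while those which already split are kept (Proposition
\ref{all}). The first step (Lemma \ref{line}) is a variant of a familiar
argument at an almost extremal segment; compare \cite{L}, \cite{P},
\cite{BJLPS}, and the splitting of tangent cones in \cite{Ch}.

In Section 4 we apply this alternately to $f$ and to $f^{-1}$, and obtain
the main result (Theorem \ref{main}): \emph{if $X$ is super-reflexive and
$Y$ is uniformly homeomorphic, or just coarse Lipschitz equivalent, to $X$,
then $X_\U$ and $Y_\U$ are linearly isomorphic for some ultrafilter $\U$.}
The Banach-Mazur distance of the ultrapowers is at most the nonlinear
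distance of the spaces. Thus the linear, Lipschitz, uniform and coarse
classifications of super-reflexive spaces coincide up to ultrapowers
(Corollary \ref{tfae}). We give applications to Banach lattices (Corollary
\ref{lattice}) and to asymptotically Hilbertian spaces (Corollary
\ref{hilbert}). We do not settle the question for spaces which are not
super-reflexive.

Section 5 is independent of Sections 3 and 4. There we bound the convex
Szlenk index of $X^*$ by that of $Y^*$, when $X$ and $Y$ are reflexive, $X$
has Szlenk index $\omega_0$ and $X$ coarse Lipschitz embeds into $Y$
(Theorem \ref{dual}). The closest earlier results are the qualitative
theorem of \cite{BKL} and the estimates for spreading models in \cite{K};
see \cite{BL} for an account. It follows that the class of separable
reflexive asymptotic-$\ell_p$ spaces, $1<p<\infty$, is stable under uniform
homeomorphisms (Corollary \ref{asymp}).

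\section{Ultrapowers and coarse Lipschitz maps}\label{ultra}

All Banach spaces are real. We write $X_\U$ for the ultrapower of $X$ along
an ultrafilter $\U$, and we identify $X$ with the subspace of constant
families. Throughout, $\N$ is a fixed free ultrafilter on $\mathbb N$.

Suppose $\U_j$ is an ultrafilter on a set $I_j$ for each $j\in J$, and $\W$
is an ultrafilter on $J$. The subsets $A$ of the disjoint union of the $I_j$
such that $\{j:A\cap I_j\in\U_j\}\in\W$ form an ultrafilter $\U$. For every
$X$, the ultraproduct of the spaces $X_{\U_j}$ along $\W$ is canonically
isometric to $X_\U$, by an isometry which fixes $X$. So an ultraproduct of
ultrapowers of $X$, and in particular an ultrapower of an ultrapower, is
again an ultrapower of $X$. We make this identification without comment.

A map $f:X\to Y$ is a \emph{coarse Lipschitz embedding with distortion $D$}
if for some $B\ge0$ we have
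\begin{equation}\label{cl}
\|x-x'\|-B\le\|f(x)-f(x')\|\le D\|x-x'\|+B\qquad (x,x'\in X).
\end{equation}
It is a \emph{coarse Lipschitz equivalence} if $B$ can be chosen so that, in
addition, every point of $Y$ is within $B$ of $f(X)$. Replacing $f$ by
$x\mapsto(f(Rx)-f(0))/R$ replaces $B$ by $B/R$. Hence we may always suppose
that $f(0)=0$ and that $B$ is as small as we wish.

Let $d_c(X,Y)$ be the infimum of the distortions of the coarse Lipschitz
equivalences from $X$ to $Y$. A uniform homeomorphism and its inverse are
Lipschitz at large distances, so $d_c(X,Y)<\infty$ if $X$ and $Y$ are
uniformly homeomorphic. More precisely, Lemma 5.2 of \cite{GKL} shows that
$d_c(X,Y)$ is at most the uniform distance $d_u(X,Y)$ considered there.

We will call $f:X\to Y$ a \emph{$D$-map} if it is a bijection, $f(0)=0$ and
$$\|x-x'\|\le\|f(x)-f(x')\|\le D\|x-x'\|\qquad(x,x'\in X).$$
Then $Df^{-1}$ is also a $D$-map. An ultraproduct of $D$-maps, defined
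coordinatewise, is a $D$-map. The following lemma is essentially in
\cite{HM}.

\begin{Lem}\label{blowdown}
If $D=d_c(X,Y)<\infty$, there is a $D$-map from $X_\N$ onto $Y_\N$. If
moreover $X$ is super-reflexive, then so is $Y$.
\end{Lem}

\begin{proof}
Choose equivalences $f_n$ with $f_n(0)=0$, distortion $D+1/n$ and $B=1/n$.
Then $g((x_n))=(f_n(x_n))$ is well defined and satisfies the required
inequalities. If $(y_n)$ is bounded in $Y$, choose $x_n$ with
$\|f_n(x_n)-y_n\|\le1/n$. Then $\|x_n\|\le\|y_n\|+2/n$ and
$g((x_n))=(y_n)$, so $g$ is onto.

If $X_\N$ is reflexive, the restriction of $g^{-1}$ to any
finite-dimensional subspace of $Y$ has a point of differentiability. Hence
$Y$ is crudely finitely representable in $X$, and the last statement
follows.
\end{proof}

We need one result from the model theory of Banach spaces.

\begin{Prop}\label{chain}
Let $X_0,Y_0$ be Banach spaces and let $(\U_n)$ be a sequence of
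ultrafilters. Put $X_{n+1}=(X_n)_{\U_n}$ and $Y_{n+1}=(Y_n)_{\U_n}$, and let
$X_\infty$ and $Y_\infty$ be the completions of $\bigcup_nX_n$ and
$\bigcup_nY_n$. Then there is an ultrafilter $\U$ such that $(X_0)_\U$ is
linearly isometric to $(X_\infty)_\U$ and $(Y_0)_\U$ is linearly isometric
to $(Y_\infty)_\U$.
\end{Prop}

\begin{proof}
Regard each pair $(X_n,Y_n)$ as a two-sorted normed space structure
(\cite{HI}, see also \cite{BBHU}). By {\L}o\'s's theorem it is an elementary
substructure of the next pair. By the theorem on unions of elementary
chains, $(X_0,Y_0)$ is an elementary substructure of $(X_\infty,Y_\infty)$.
The Keisler-Shelah theorem states that two elementarily equivalent
structures have isometrically isomorphic ultrapowers with respect to some
ultrafilter; see \cite{S} for Banach spaces and \cite{HI} for normed space
structures. This is the assertion.
\end{proof}

\section{Splitting of Lipschitz isomorphisms}\label{split}

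If $F:X\to Z$ is a Lipschitz map with $F(0)=0$, we put
$$S(F)=\{e\in X:\ F(x+te)=F(x)+tF(e)\ \text{ for all }x\in X,\
t\in\mathbb R\},$$
and we say that $F$ \emph{splits} along the vectors of $S(F)$. It is
immediate that $S(F)$ is a linear subspace and that $F$ is linear on it. If
$f$ is a $D$-map, $e\in S(f)$ and $y=f(x)$, then
$f^{-1}(y+tf(e))=x+te=f^{-1}(y)+te$. By symmetry,
\begin{equation}\label{sym}
f(S(f))=S(f^{-1}).
\end{equation}

Given points $a_n\in X$ and numbers $r_n>0$, consider the rescaled maps
$$F_n(x)=\frac{F(a_n+r_nx)-F(a_n)}{r_n}.$$
Their ultraproduct $G:X_\N\to Z_\N$ will be called a \emph{blow-up} of $F$.

Let $f:X\to Y$ be a $D$-map. A \emph{refinement} of $f$ is a $D$-map
$g:X_\U\to Y_\U$, for some ultrafilter $\U$, such that $S(f)\subset S(g)$
and $g=f$ on $S(f)$. We do not require that $g$ agree with $f$ anywhere
else. The following properties are clear from the definitions.
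\begin{enumerate}
\item[(a)] A refinement of a refinement of $f$ is a refinement of $f$.
\item[(b)] If $g$ is an ultraproduct of $D$-maps $g_j$, every bounded family
$(v_j)$ with $v_j\in S(g_j)$ represents an element of $S(g)$. In particular
an ultraproduct of refinements of $f$ is a refinement of $f$.
\item[(c)] Every blow-up of $f$ is a refinement of $f$. Indeed each rescaled
map $f_n$ is a $D$-map, and $f_n(x+te)=f_n(x)+tf(e)$ for $e\in S(f)$.
\end{enumerate}

We first produce one direction of splitting, over which we have no control.

\begin{Lem}\label{line}
Suppose $X$ is uniformly smooth, $Z$ is uniformly convex, and $F:X\to Z$ has
Lipschitz constant exactly $L>0$. Then there are a blow-up $G$ of $F$ and a
vector $v\in S(G)$ with $\|v\|=1$ and $\|G(v)\|=L$.
\end{Lem}

\begin{proof}
We may suppose $L=1$. Choose $a_n\in X$, $s_n>0$, and norm-one elements
$v_n\in X$ and $z_n^*\in Z^*$, such that
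$$z_n^*\big(F(a_n+s_nv_n)-F(a_n-s_nv_n)\big)\ge2s_n(1-n^{-2}).$$
Put $r_n=s_n/n$. The rescaled maps $F_n$ are $1$-Lipschitz and
\begin{equation}\label{long}
z_n^*\big(F_n(nv_n)-F_n(-nv_n)\big)\ge2n-\frac2n.
\end{equation}

Let $\rho$ be the modulus of smoothness of $X$, and let $v_n^*$ be the
norm-one functional with $v_n^*(v_n)=1$. For every $u\in X$ we have
$\|v_n+u\|+\|v_n-u\|\le2+2\rho(\|u\|)$ and $\|v_n-u\|\ge1-v_n^*(u)$, so that
$$\|v_n+u\|\le1+v_n^*(u)+2\rho(\|u\|).$$
If $\|x\|\le R$ and $0\le t\le R$, this gives
\begin{align*}
\|nv_n+x\|&\le n+v_n^*(x)+2n\rho(2R/n),\\
\|nv_n-x-tv_n\|&\le n-v_n^*(x)-t+2n\rho(2R/n).
\end{align*}
Now go from $-nv_n$ to $nv_n$ by way of $x$ and $x+tv_n$. By (\ref{long}),
\begin{align*}
z_n^*\big(F_n(x+tv_n)-F_n(x)\big)
&\ge2n-\frac2n-\|nv_n+x\|-\|nv_n-x-tv_n\|\\
&\ge t-\frac2n-4n\rho(2R/n).
\end{align*}
Since $X$ is uniformly smooth, $n\rho(2R/n)\to0$ for each $R$.

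Let $G$ be the corresponding blow-up, let $v=(v_n)\in X_\N$, and let $z^*$
be the norm-one functional on $Z_\N$ given by $(z_n^*)$. We have shown that
$$z^*\big(G(x+tv)-G(x)\big)\ge t\ge\|G(x+tv)-G(x)\|$$
for all $x\in X_\N$ and $t>0$. The space $Z_\N$ is uniformly convex, so its
unit ball contains exactly one vector $w$ with $z^*(w)=1$. Hence
$G(x+tv)-G(x)=tw$ for all $x$ and all $t>0$. Replacing $x$ by $x-tv$ gives
the same identity for negative $t$, and $x=0$ gives $w=G(v)$.
\end{proof}

Next we steer this direction towards a prescribed one.

\begin{Lem}\label{steer}
Suppose $X$ and $Y$ are super-reflexive and $f:X\to Y$ is a $D$-map. Let
$e\in X$ and $\eta>0$. Then there are a refinement $g$ of $f$ and a vector
$v\in S(g)$ with $\|v-e\|\le\eta$.
\end{Lem}

\begin{proof}
By the theorems of Enflo \cite{E} and Asplund \cite{A}, each of $X$ and $Y$
has an equivalent norm $|\cdot|$ which is both uniformly convex and
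uniformly smooth. The blow-ups of $f$ do not depend on the choice of
equivalent norms, so by (c) they are refinements of $f$ for the original
norms. Thus it is enough to find a blow-up $g$ and $v\in S(g)$ with $|v-e|$
as small as we wish. We may suppose $|e|=1$.

Choose $e^*\in X^*$ with $|e^*|=e^*(e)=1$, and use the same symbol for its
natural extension to $X_\N$. Let $K$ be the Lipschitz constant of $f$ for
the new norms. For $\lambda>K$ consider
$$F(x)=(f(x),\lambda e^*(x))\in(Y,|\cdot|)\oplus_2\mathbb R.$$
The target is uniformly convex, and the Lipschitz constant $L$ of $F$ is at
least $\lambda$. Let $G$ and $v$ be given by Lemma \ref{line}. Since $e^*$
is linear, $G=(g,\lambda e^*)$, where $g$ is a blow-up of $f$. Hence
$v\in S(g)$, $|v|=1$, and
$$\lambda^2\le L^2=|g(v)|^2+\lambda^2e^*(v)^2\le K^2+\lambda^2e^*(v)^2.$$
Replacing $v$ by $-v$ if necessary, we obtain
$$|v+e|\ge e^*(v+e)\ge1+(1-K^2\lambda^{-2})^{1/2}.$$
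As $(X_\N,|\cdot|)$ is uniformly convex, $|v-e|$ is as small as we wish when
$\lambda$ is large enough.
\end{proof}

\begin{Prop}\label{all}
Suppose $X$ and $Y$ are super-reflexive and $f:X\to Y$ is a $D$-map. Then
$f$ has a refinement $g$ with $X\subset S(g)$.
\end{Prop}

\begin{proof}
Let $J$ be the set of pairs $j=(E,k)$, where $E$ is a finite subset of $X$
and $k\in\mathbb N$, directed in the natural way. Fix $j=(E,k)$. Ultrapowers
of super-reflexive spaces are super-reflexive, so we may apply Lemma
\ref{steer} successively to the elements of $E$, each time to the refinement
just obtained. A vector which splits at one step still splits at all later
steps. By (a) we obtain a refinement $g_j$ of $f$ and vectors
$v_j(e)\in S(g_j)$ such that $\|v_j(e)-e\|\le1/k$ for $e\in E$. Put
$v_j(e)=0$ for $e\in X\setminus E$.

Let $\W$ be an ultrafilter on $J$ which contains the order filter, and let
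$g$ be the ultraproduct of the maps $g_j$ along $\W$. By (b), $g$ is a
refinement of $f$. For each $e\in X$ the family $(v_j(e))_j$ is bounded and
represents $e$, so $e\in S(g)$, again by (b).
\end{proof}

\section{Isomorphic ultrapowers}\label{iso}

We can now prove our main result.

\begin{Thm}\label{main}
Suppose $X$ is super-reflexive and $Y$ is uniformly homeomorphic, or more
generally coarse Lipschitz equivalent, to $X$. Then there are an ultrafilter
$\U$ and a linear isomorphism $T$ from $X_\U$ onto $Y_\U$ with
$$\|T\|\,\|T^{-1}\|\le d_c(X,Y).$$
\end{Thm}

\begin{proof}
Let $D=d_c(X,Y)$, $X_0=X_\N$ and $Y_0=Y_\N$. By Lemma \ref{blowdown} these
spaces are super-reflexive and there is a $D$-map $f_0:X_0\to Y_0$. We
construct $D$-maps $f_n:X_n\to Y_n$ such that $f_{n+1}$ is a refinement of
$f_n$ and
$$X_n\subset S(f_{n+1})\quad\text{for even }n,\qquad
Y_n\subset S(f_{n+1}^{-1})\quad\text{for odd }n.$$

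For even $n$ we apply Proposition \ref{all} to $f_n$. For odd $n$ we apply
it to the $D$-map $Df_n^{-1}$, and obtain a refinement $h$ with
$Y_n\subset S(h)$. We put $f_{n+1}=(D^{-1}h)^{-1}$, which is a $D$-map. Then
$S(f_{n+1}^{-1})=S(h)$ contains $Y_n$, and $f_{n+1}^{-1}=f_n^{-1}$ on
$S(f_n^{-1})$. By (\ref{sym}), $f_{n+1}$ is a refinement of $f_n$. In both
cases $X_{n+1}$ and $Y_{n+1}$ are ultrapowers of $X_n$ and $Y_n$ along one
and the same ultrafilter.

The subspaces $S(f_n)$ increase, and the linear maps $f_n|_{S(f_n)}$ extend
one another. They therefore define a linear map $T_0$ on $\bigcup_nS(f_n)$
with
$$\|x\|\le\|T_0x\|\le D\|x\|.$$
By the even steps, the domain of $T_0$ is $\bigcup_nX_n$. By (\ref{sym}) its
range is $\bigcup_nS(f_n^{-1})$, and by the odd steps this is
$\bigcup_nY_n$. Hence $T_0$ extends to an isomorphism of the completion
$X_\infty$ of $\bigcup_nX_n$ onto the completion $Y_\infty$ of
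$\bigcup_nY_n$, with the same bounds.

Finally apply Proposition \ref{chain} to the chain
$(X,Y),(X_0,Y_0),(X_1,Y_1),\dots$. It provides an ultrafilter $\U$ such that
$X_\U$ and $Y_\U$ are isometric to $(X_\infty)_\U$ and $(Y_\infty)_\U$. The
ultrapower of $T_0$ along $\U$ is the required isomorphism.
\end{proof}

\begin{Cor}\label{tfae}
Let $X$ and $Y$ be Banach spaces, one of which is super-reflexive. The
following assertions are equivalent:\newline
(i) $X$ and $Y$ have linearly isomorphic ultrapowers.\newline
(ii) $X$ and $Y$ have Lipschitz isomorphic ultrapowers.\newline
(iii) $X$ and $Y$ have uniformly homeomorphic ultrapowers.\newline
(iv) $X$ and $Y$ have coarse Lipschitz equivalent ultrapowers.\newline
(v) $X^*$ and $Y^*$ have linearly isomorphic ultrapowers.
\end{Cor}

\begin{proof}
Clearly (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) $\Rightarrow$ (iv). If
(iv) holds, we apply Theorem \ref{main} to the two ultrapowers and obtain
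(i). Each of (i) and (v) forces both spaces to be super-reflexive. Then
$(X_\U)^*=(X^*)_\U$ and $(Y_\U)^*=(Y^*)_\U$, so (i) and (v) are equivalent.
\end{proof}

We give two applications for which mutual complementation is not enough.
Recall that $Y$ has \emph{local unconditional structure} in the sense of
\cite{DPR} if, for some $C$, each finite-dimensional subspace of $Y$ lies in
a finite-dimensional subspace with a $C$-unconditional basis. Banach
lattices have this property. The results of \cite{HM} only show that a
uniform homeomorph of a super-reflexive lattice is complemented in a
lattice.

\begin{Cor}\label{lattice}
If $Y$ is uniformly homeomorphic to a super-reflexive Banach lattice, then
some ultrapower of $Y$ is isomorphic to a Banach lattice, and $Y$ has local
unconditional structure.
\end{Cor}

\begin{proof}
The first statement follows from Theorem \ref{main}, since ultrapowers of
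lattices are lattices. So $Y_\U$ has local unconditional structure, with
some constant $C$. A finite-dimensional subspace $E$ of $Y$ then lies in a
finite-dimensional subspace $F$ of $Y_\U$ with a $C$-unconditional basis.
Extend a basis of $E$ to a basis of $F$ and choose representatives, constant
for the vectors of $E$. Evaluation at a suitable coordinate is a
$2$-isomorphic embedding of $F$ into $Y$ which fixes $E$.
\end{proof}

A space $X$ is \emph{asymptotically Hilbertian} if there is a constant $K$
such that, for every $n$, some finite-codimensional subspace of $X$ has all
its $n$-dimensional subspaces $K$-isomorphic to $\ell_2^n$. Such spaces are
reflexive, and they include all weak Hilbert spaces \cite{Pi}. For the
$2$-convexified Tsirelson space, the first part of the next result is due to
Johnson, Lindenstrauss and Schechtman \cite{JLS}. They also showed that the
summand $\ell_2$ cannot be omitted.

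\begin{Cor}\label{hilbert}
Let $X$ be separable and asymptotically Hilbertian.\newline
(i) If $Y$ is uniformly homeomorphic to $X$, then $X\oplus\ell_2$ is
linearly isomorphic to $Y\oplus\ell_2$.\newline
(ii) If $X$ contains no copy of $\ell_2$ and $Y$ is Lipschitz isomorphic to
$X$, then $X$ and $Y$ have linearly isomorphic subspaces of finite
codimension.
\end{Cor}

\begin{proof}
For any ultrafilter $\U$, taking weak limits gives $X_\U=X\oplus H$, where
$H$ consists of the families which are weakly null along $\U$. The space $H$
lies in the ultrapower of every closed finite-codimensional subspace of $X$.
So its finite-dimensional subspaces are $K$-Euclidean, and $H$ is isomorphic
to a Hilbert space. In particular $X$ is super-reflexive.

(i) Let $T:X_\U\to Y_\U$ be given by Theorem \ref{main}. Then $Y$ embeds
into $X\oplus H$, so $Y$ is asymptotically Hilbertian too, and
$Y_\U=Y\oplus H'$ with $H'$ isomorphic to a Hilbert space. Since $X$ and $Y$
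are separable, we can choose increasing sequences of separable subspaces
$H_n\subset H$ and $H_n'\subset H'$ with
$$T(X\oplus H_n)\subset Y\oplus H_n',\qquad
T^{-1}(Y\oplus H_n')\subset X\oplus H_{n+1}.$$
If $H_\infty$ and $H'_\infty$ are the closures of their unions, then $T$
maps $X\oplus H_\infty$ onto $Y\oplus H'_\infty$. It remains to add $\ell_2$
to both sides.

(ii) By G\^ateaux differentiation $Y$ embeds linearly into $X$ \cite{HM}, so
it contains no copy of $\ell_2$. Hence the off-diagonal entries of an
isomorphism from $X\oplus\ell_2$ onto $Y\oplus\ell_2$ are strictly singular.
Its diagonal part is therefore a Fredholm operator, and so is the entry
which maps $X$ into $Y$.
\end{proof}

{\it Remark.} Super-reflexivity is used in an essential way in Lemma
\ref{line}. Consider the isometric embedding of the line into
$L_1(\mathbb R)$ which sends $t\ge0$ to $\chi_{[0,t]}$ and $t<0$ to
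$-\chi_{[t,0]}$. In each of its blow-ups, consecutive increments are
disjoint, so no blow-up splits along a nonzero vector. We make no claim
about Theorem \ref{main} for spaces which are not super-reflexive.

\section{The convex Szlenk index of the dual}\label{szlenk}

We use the notation of \cite{GKL}. Let $Z$ be separable and let
$K\subset Z^*$ be weak$^*$-compact. We write $\iota_\epsilon K$ for what
remains of $K$ after removing all its relatively weak$^*$-open subsets of
diameter at most $\epsilon$, and $\hat\iota_\epsilon K$ for the
weak$^*$-closed convex hull of $\iota_\epsilon K$. Then $\Sz(Z)\le\omega_0$
means that for each $\epsilon>0$ some $\iota_\epsilon^nB_{Z^*}$ is empty.
The \emph{convex Szlenk index} $\Cz(Z,\epsilon)$ is the least $n$ such that
$\hat\iota_\epsilon^nB_{Z^*}$ is empty, or $\infty$ if there is none.

A \emph{weakly null tree of height $n$} is a bounded family $(z_a)$, indexed
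by the nonempty nodes of a countably branching tree with $n$ levels, such
that the successors of the root and of each non-terminal node form a weakly
null sequence. We write $|a|$ for the level of $a$ and $\beta$ for a branch.
A subtree is \emph{full} if it retains infinitely many successors of the
root and of each of its non-terminal nodes. Let $N(Z,\sigma)$ be the least
$N$ for which $Z$ contains a weakly null tree of height $N+1$ with
$\|z_a\|\le\sigma$ for all $a$ and $\|\sum_{a\in\beta}z_a\|>1$ on every
branch, or $\infty$ if there is none.

We need three facts from \cite{GKL}, for a separable reflexive space $Z$.
\begin{enumerate}
\item[(G1)] If $\Sz(Z)\le\omega_0$, then $Z$ has an equivalent
asymptotically uniformly smooth norm with a modulus of power type $r>1$
(Theorem 4.8 and Proposition 2.8). Consequently there is a constant $C$ such
that every weakly null sequence $(u_i)$ in $B_Z$ satisfies
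$$\lim_{i_1,\N}\cdots\lim_{i_N,\N}\|u_{i_1}+\cdots+u_{i_N}\|\le CN^{1/r}.$$
\item[(G2)] If $0<\sigma<1$ and $N=N(Z,\sigma)<\infty$, there are numbers
$\epsilon_j\ge0$ with $\sum_{j=1}^{N+1}\epsilon_j\ge(12\sigma)^{-1}$, and a
weakly null tree $(z_a^*)$ of height $N+1$ in $Z^*$, such that
$\|z_a^*\|\ge\epsilon_{|a|}$ and $\|\sum_{a\in\beta}z_a^*\|\le1$ on every
branch (Lemma 4.3 and Proposition 3.4).
\item[(G3)] Up to absolute constants in the argument, the function
$\tau\mapsto(\Cz(Z,\tau)-1)^{-1}$ is equivalent on $(0,1)$ to the dual Young
function
$$\tau\mapsto\sup_{0<\sigma\le1}\big(\sigma\tau-N(Z,\sigma)^{-1}\big)$$
(Theorem 4.4 and Proposition 2.8).
\end{enumerate}

For $f:X\to Y$ satisfying (\ref{cl}), and $x\in X$, $y^*\in Y^*$, $s\ge1$,
put
$$P_s(x,y^*)=\sup_{z\in X}\ \frac1s\,y^*\big(f(z+sx)-f(z)\big).$$
This is modelled on the norms in the proof of Theorem 5.3 of \cite{GKL},
where the supremum is also taken over the direction. Note that
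$P_s(0,0)=0$ and
\begin{equation}\label{upper}
P_s(x,y^*)\le\|y^*\|\,(D\|x\|+B).
\end{equation}
In the next lemma a zigzag path takes the place of the Gorelik principle.

\begin{Lem}\label{zigzag}
Suppose $Y$ is reflexive and $f:X\to Y$ satisfies (\ref{cl}) with
$B=\theta>0$. Let $(u_i)$ be a weakly null sequence in $X$ with
$\|u_i\|\ge\epsilon$, and suppose that
$$\lim_{i_1,\N}\cdots\lim_{i_N,\N}\|u_{i_1}+\cdots+u_{i_N}\|\le\theta N.$$
Let $x\in X$, $y^*\in Y^*$, $s\ge1$ and $c\ge0$. Then, after passing to a
subsequence, there is a weakly null sequence $(y_i^*)$ in $Y^*$ with
$\|y_i^*\|\le c$ such that for all $i$
$$P_s(x+u_i,y^*+y_i^*)\ge P_{Ns}(x,y^*)+\frac{c\epsilon}4
-\theta\big(2+c+(D+1)\|y^*\|\big).$$
\end{Lem}

\begin{proof}
Choose $z_0$ with
$y^*(f(z_0+Nsx)-f(z_0))\ge Ns\,(P_{Ns}(x,y^*)-\theta)$, and put
$$z_l=z_0+s\sum_{m=1}^l(x+u_{i_m})\qquad(1\le l\le N).$$
The iterated limit of $\|f(z_N)-f(z_0+Nsx)\|$ is at most
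$DNs\theta+\theta\le(D+1)Ns\theta$. Hence the iterated limit of
$y^*(f(z_N)-f(z_0))$ is at least $Ns\alpha$, where
$$\alpha=P_{Ns}(x,y^*)-\theta-(D+1)\theta\|y^*\|.$$
So for some $l$ the iterated limit of $y^*(f(z_l)-f(z_{l-1}))$ is at least
$s\alpha$. We can therefore fix $i_1,\dots,i_{l-1}$, and with them a point
$z=z_{l-1}$, such that the vectors
$$v_i=\frac1s\big(f(z+s(x+u_i))-f(z)\big)$$
satisfy $y^*(v_i)>\alpha-\theta/2$ for infinitely many $i$.

Passing to a subsequence, we may suppose that this holds for all $i$, that
$v_i\to v$ weakly, and that $\|v_i-v\|\to\ell$. By (\ref{cl}) and the weak
lower semicontinuity of the norm, for each $i$
$$\|v_i-v\|+\ell\ge\liminf_j\|v_i-v_j\|\ge\liminf_j\|u_i-u_j\|-\theta
\ge\epsilon-\theta.$$
Thus $2\ell\ge\epsilon-\theta$. Choose $w_i^*\in B_{Y^*}$ with
$w_i^*(v_i-v)=\|v_i-v\|$. We may suppose that $w_i^*\to w^*$ weakly, and we
put $y_i^*=\frac c2(w_i^*-w^*)$. This sequence is weakly null,
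$\|y_i^*\|\le c$, and
$$\lim_iy_i^*(v_i)=\lim_iy_i^*(v_i-v)=\frac{c\ell}2\ge
\frac{c(\epsilon-\theta)}4.$$
After discarding finitely many terms,
$y_i^*(v_i)\ge c\epsilon/4-c\theta-\theta/2$. Since
$P_s(x+u_i,y^*+y_i^*)\ge(y^*+y_i^*)(v_i)$, the lemma follows.
\end{proof}

\begin{Prop}\label{trees}
Suppose $X$ and $Y$ are separable and reflexive, $\Sz(X)\le\omega_0$, and
$X$ coarse Lipschitz embeds into $Y$ with distortion $D$. Let $(x_a)$ be a
weakly null tree of height $n$ in $X$ with $\|x_a\|\ge\epsilon_{|a|}$. Let
$c_1,\dots,c_n\ge0$ and $\eta>0$. Then there is a weakly null tree $(y_a^*)$
in $Y^*$, indexed by a full subtree, such that $\|y_a^*\|\le c_{|a|}$ and on
every branch
$$D\,\Big\|\sum_{a\in\beta}x_a\Big\|\,\Big\|\sum_{a\in\beta}y_a^*\Big\|
\ge\frac14\sum_{j=1}^nc_j\epsilon_j-\eta.$$
\end{Prop}

\begin{proof}
Put $c=\sum_jc_j$ and let $\theta>0$. Choose an embedding $f$ with
$B=\theta$. Since the tree is bounded, (G1) provides an integer $N$ such
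that the hypothesis of Lemma \ref{zigzag} holds for every sequence of
successors in the tree.

We apply the lemma level by level, starting at the root with $x=0$ and
$y^*=0$. To pass from a node $a$ of level $j-1$ to its successors we take
$s=N^{n-j}$, $x=\sum_{b\le a}x_b$ and $y^*=\sum_{b\le a}y_b^*$, with the
constants $c_j$ and $\epsilon_j$. This defines a full subtree and a weakly
null tree $(y_a^*)$. At each node $a$ of level $j$ we have
$$P_{N^{n-j}}\Big(\sum_{b\le a}x_b,\sum_{b\le a}y_b^*\Big)\ge
\frac14\sum_{l=1}^jc_l\epsilon_l-j\theta\big(2+(D+2)c\big).$$
Take $j=n$ and use (\ref{upper}). The conclusion follows if $\theta$ was
chosen small enough in terms of $n$, $c$, $D$ and $\eta$.
\end{proof}

\begin{Thm}\label{dual}
There is an absolute constant $C$ with the following property. Suppose $X$
and $Y$ are separable and reflexive, $\Sz(X)\le\omega_0$, and $X$ coarse
Lipschitz embeds into $Y$ with distortion $D$. Then
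$$\Cz(X^*,\tau)\le\Cz\Big(Y^*,\frac{\tau}{CD}\Big)\qquad(0<\tau<1).$$
\end{Thm}

\begin{proof}
Suppose $0<\sigma<1$ and $N=N(X^*,\sigma)<\infty$. Apply (G2) to $Z=X^*$,
and then Proposition \ref{trees} to the resulting tree in $X$, with all
$c_j=1$ and $\eta$ small. We obtain a weakly null tree $(y_a^*)$ of height
$N+1$ in $B_{Y^*}$ such that on every branch
$$D\,\Big\|\sum_{a\in\beta}y_a^*\Big\|\ge\frac1{48\sigma}-\eta>
\frac1{50\sigma}.$$
Multiplying this tree by $50D\sigma$ shows that
$$N(Y^*,50D\sigma)\le N(X^*,\sigma).$$
Hence the dual Young function of $N(X^*,\cdot)^{-1}$ at $\tau$ is at least
that of $N(Y^*,\cdot)^{-1}$ at $\tau/(50D)$. The theorem now follows from
(G3).
\end{proof}

The hypotheses on $X$ are automatic if $Y$ is reflexive and both $\Sz(Y)$
and $\Sz(Y^*)$ are at most $\omega_0$, since this class of spaces is stable
under coarse Lipschitz embeddings \cite{BKL}. It contains the separable
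super-reflexive spaces.

Recall that a separable reflexive space is \emph{asymptotic-$\ell_p$} if,
for some $C$ and all $n$, every normalized weakly null tree of height $n$
has a branch which is $C$-equivalent to the basis of $\ell_p^n$. For
$1<p<\infty$ the dual is then asymptotic-$\ell_{p'}$, where $1/p+1/p'=1$
\cite{MMT}, and both Szlenk indices are at most $\omega_0$.

\begin{Cor}\label{asymp}
Suppose $Y$ is separable and reflexive, with $\Sz(Y)\le\omega_0$ and
$\Sz(Y^*)\le\omega_0$, and $X$ is uniformly homeomorphic to $Y$.
Then:\newline
(i) There is a constant $C$ such that for $0<\tau<1$
$$\Cz(X^*,\tau)\le\Cz(Y^*,\tau/C),\qquad
\Cz(Y^*,\tau)\le\Cz(X^*,\tau/C).$$
(ii) If $Y$ is asymptotic-$\ell_p$, where $1<p<\infty$, then so is $X$.
\end{Cor}

\begin{proof}
By \cite{BKL}, $X$ satisfies the same hypotheses as $Y$, and (i) follows by
applying Theorem \ref{dual} in both directions.

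For (ii), upper $\ell_p$ estimates on weakly null trees of finite height
pass from $Y$ to $X$, since they are stable under coarse Lipschitz
equivalences \cite{CFL}. Suppose the lower estimates fail in $X$. By the
usual pruning argument, for every $\gamma>0$ there are then a normalized
weakly null tree $(x_a)$ of some height $n$, and scalars $t_j$ with
$\sum_j|t_j|^p=1$, such that $\|\sum_{a\in\beta}t_{|a|}x_a\|\le\gamma$ on
every branch. Apply Proposition \ref{trees} to the tree $(t_{|a|}x_a)$, with
$\epsilon_j=|t_j|$, $c_j=|t_j|^{p-1}$ and $\eta=1/8$. We obtain a weakly
null tree in $Y^*$ with $\|y_a^*\|\le c_{|a|}$ and
$\|\sum_{a\in\beta}y_a^*\|\ge(8D\gamma)^{-1}$ on every branch. Since
$\sum_jc_j^{p'}=1$ and $Y^*$ is asymptotic-$\ell_{p'}$, this is impossible
for small $\gamma$.
\end{proof}

\end{document}
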